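\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{Salem numbers as stretch factors in optimal genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let~$g\ge14$. We show that all but finitely many Salem numbers of degree~$2d$ are pseudo-Anosov
stretch factors on the closed orientable surface of genus~$g$ if and only if~$d\le g$. No powers are taken.
The realisation extends to reciprocal algebraic integers~$\lambda>1$ of Mahler measure at
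most~$\lambda^{1+\varepsilon}$, where~$\varepsilon>0$ depends only on~$g$.
\end{abstract}

\maketitle

\section{Introduction}

Given a surface, one would like to recognise its pseudo-Anosov stretch factors from their minimal
polynomials. In this article, we do so for Salem numbers and orientable invariant foliations, up to
finitely many exceptions, on every closed orientable surface~$\Sigma_g$ of genus~$g\ge 14$.
The degree turns out to be the only obstruction.

An algebraic integer~$\lambda>1$ is reciprocal if~$\lambda^{-1}$ is one of its Galois conjugates.
It is a Salem number if, in addition, it has degree at least four and its remaining conjugates are unimodular.
Fried~\cite{Fried} proved that a stretch factor~$\lambda$ is a bi-Perron number: it is a unit whose conjugates,
apart from~$\lambda$ and at most one of~$\pm\lambda^{-1}$, have modulus strictly between~$\lambda^{-1}$
and~$\lambda$. He asked whether the converse holds up to powers. Pankau~\cite{Pankau} showed that it does for
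Salem numbers, and Liechti and Pankau~\cite{LP} extended this to all bi-Perron numbers with real or
unimodular conjugates. Kenyon~\cite{Kenyon} realised the cubic Pisot numbers of norm one.
Pankau's theorem requires a power that depends on the number, and a genus that is quadratic in the degree.

In genus~$g$, the stretch factor of a pseudo-Anosov homeomorphism with orientable invariant foliations
is, up to sign, an eigenvalue on homology, so its degree is at most~$2g$. Shin~\cite{Shin} found Salem numbers that attain this bound,
and the degrees that occur were determined by Strenner~\cite{Strenner}; see also Lanneau and
Liechti~\cite{LL}. These constructions prescribe the degree. Our first result prescribes the number itself.

\begin{thm}
\label{salem}
For integers~$g\ge14$ and~$d\ge2$, the following are equivalent.
\begin{enumerate}
\item[(a)] We have~$d\le g$.
\item[(b)] All but finitely many Salem numbers of degree~$2d$ are stretch factors of
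orientation-preserving pseudo-Anosov homeomorphisms of~$\Sigma_g$ with orientable invariant foliations.
\item[(c)] All but finitely many Salem numbers of degree~$2d$ are stretch factors of
pseudo-Anosov homeomorphisms of~$\Sigma_g$.
\end{enumerate}
\end{thm}

In particular, all large powers of any Salem number of degree~$2d$ are stretch factors in genus~$\max(d,14)$.
With non-orientable foliations, stretch factors of degree up to~$6g-6$ occur in genus~$g$, so
the sharpness of the genus in~(c) is not a matter of degrees. It comes from the prime two.

\begin{prop}
\label{obstruction}
If~$d>g\ge2$, then infinitely many Salem numbers of degree~$2d$ are not the stretch factor of any
pseudo-Anosov homeomorphism of~$\Sigma_g$.
\end{prop}

\begin{proof}
Let~$\lambda$ be a stretch factor on~$\Sigma_g$ whose minimal polynomial~$P$ is irreducible modulo two.
Let~$\Sigma^\circ$ be the complement of the at most~$4g-4$ singularities, and let~$\widehat\Sigma^\circ$ be
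the possibly trivial double cover that orients the foliations. A lift of the homeomorphism has one of~$\pm\lambda$ as an
eigenvalue on~$H_1(\widehat\Sigma^\circ;\R)$. By the exact transfer sequence
\[ H_1(\Sigma^\circ;\F_2)\to H_1(\widehat\Sigma^\circ;\F_2)\to H_1(\Sigma^\circ;\F_2),\]
the reduction of~$P$ divides the characteristic polynomial on~$H_1(\Sigma^\circ;\F_2)$. The kernel of the map
from this space onto~$H_1(\Sigma_g;\F_2)$ is spanned by the loops around the punctures, which are permuted.
So the reduction of~$P$ has degree at most~$2g$, or it divides~$t^m-1$ for some~$m\le4g-4$.

Now take~$\alpha\in\F_{2^{2d}}^\times$ of order~$2^d+1>4g-4$. It has degree~$2d$, and~$\alpha+\alpha^{-1}$ has
degree~$d$. Lift the minimal polynomial of~$\alpha+\alpha^{-1}$ to a monic~$Q\in\Z[y]$, and choose~$D\in\Z[y]$
of degree~$d-1$ with positive leading coefficient and~$d-1$ distinct roots in~$(-2,2)$. For large~$n$, the
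polynomial~$Q_n=Q-2nD$ has~$d-1$ roots in~$(-2,2)$ and one root greater than two.
Then~$t^dQ_n(t+t^{-1})$ reduces to the minimal polynomial of~$\alpha$. It is therefore the minimal polynomial
of a Salem number that is not a stretch factor on~$\Sigma_g$.
\end{proof}

The substance of Theorem~\ref{salem} is that~(a) implies~(b). For this, the conjugates need not be
real or unimodular, and they may even grow like a small power of~$\lambda$. Recall that the Mahler
measure~$\mathrm{M}(\lambda)$ is the product of the moduli of the conjugates outside the unit circle, and that
a polynomial~$p$ of degree~$2g$ is reciprocal if~$p(t)=t^{2g}p(t^{-1})$.

\begin{thm}
\label{main}
For every~$g\ge14$, there exists~$\varepsilon>0$ with the following properties.
\begin{enumerate}
\item Let~$p\in\Z[t]$ be monic and reciprocal of degree~$2g$, and let~$\tau$ be the sum of its roots.
Assume that~$\tau\ge1/\varepsilon$ and that all coefficients of~$p$ have modulus at most~$\tau^{1+2\varepsilon}$.
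Then~$p$ is the characteristic polynomial on~$H_1(\Sigma_g;\Z)$ of an orientation-preserving pseudo-Anosov
homeomorphism with orientable invariant foliations.
\item All but finitely many reciprocal algebraic integers~$\lambda>1$ of degree at most~$2g$
with~$\mathrm{M}(\lambda)\le\lambda^{1+\varepsilon}$ are stretch factors of such homeomorphisms of~$\Sigma_g$.
\end{enumerate}
\end{thm}

Every integer symplectic matrix is induced by a pseudo-Anosov homeomorphism, by a result of
Papadopoulos~\cite{Papadopoulos}. The point of~(1) is the orientability, which makes the stretch factor equal to
the largest modulus of a root of~$p$. Some bound on the conjugates is necessary: Baik, Rafiqi and Wu~\cite{BRW}
showed that for~$g\ge10$, almost none of the bi-Perron numbers that are roots of monic reciprocal integer polynomials of
degree~$2g$ are stretch factors in genus~$g$.

Theorem~\ref{main} also allows us to prescribe the field generated by the stretch factor.

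\begin{cor}
\label{fields}
Let~$g\ge14$. A number field~$L\subset\R$ is generated by a reciprocal stretch factor of a pseudo-Anosov
homeomorphism of~$\Sigma_g$ with orientable invariant foliations if and only if~$L$ has degree at
most~$2g$ and contains a subfield of index two.
\end{cor}

Our results leave Fried's problem for general bi-Perron numbers untouched. We have not
optimised~$\varepsilon$, and we do not know whether the bound~$g\ge14$ can be dropped.

For the proof, we build a homeomorphism~$h$ and a pants decomposition so that the characteristic
polynomial of the product of~$h$ with a multitwist is an affine function of the twist exponents. Prescribing
the polynomial then becomes a linear problem, which we have to solve in large integers of given signs. That large twists
produce pseudo-Anosov homeomorphisms goes back to Long and Morton~\cite{LM} and to Fathi~\cite{Fathi}.
The flat surfaces we use are those of Thurston's construction~\cite{Thurston}.

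\textsc{Organisation}.
Section~\ref{algebra} deals with the linear problem. In Section~\ref{geometry}, we construct~$h$, study its
products with multitwists, and deduce Theorem~\ref{main}, Theorem~\ref{salem} and Corollary~\ref{fields}.

\section{Reciprocal polynomials and sums of squares}
\label{algebra}

We fix~$g\ge14$ and set~$r=g-1$. Implied constants depend only on~$g$. Let~$\cP$ be the group of integer
polynomials of degree at most~$r$. For a real polynomial~$U$, we write~$U_k$ for its coefficient of~$t^k$ and
\[ |U|^2=U(t)U(t^{-1}).\]
We also write~$[0]=1$ and~$[k]=t^k+t^{-k}$ for~$k\ge1$. If~$U\in\cP$, then~$|U|^2$ lies in the
lattice~$\Lambda$ with basis~$[0],\dots,[r]$. For a positive integer~$H$ and for~$4\le k\le r$, define
\[ W=1+Ht^8+t^r,\qquad
E_k=\begin{cases} W-t^k&\text{if } k\le7,\\ W+t^k&\text{if }k\ge8,\end{cases}\qquad
R_k=W+E_k+\dots+E_r.\]
Let~$\cF$ be the set consisting of~$W$, the polynomials~$E_k$ and the polynomials~$R_k$.

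\begin{lem}
\label{lattice}
Each of~$[0],\dots,[r]$ is an integer combination of the~$|U|^2$ with~$U\in\cF$, with coefficients of size~$O(H)$.
\end{lem}

\begin{proof}
Let~$\Lambda'$ be the integer span of these~$|U|^2$, and put~$G_k=t^{-k}W(t)+t^kW(t^{-1})$. From
\[|E_r|^2-|W|^2=G_r+1\quad\text{and}\quad |R_r|^2-4|W|^2=2G_r+1\]
we get~$1\in\Lambda'$. Then~$|E_k|^2-|W|^2=\pm G_k+1$ gives~$G_k\in\Lambda'$ for~$4\le k\le r$.
Next,~$R_k$ is a multiple of~$W$ plus a polynomial~$e=\pm t^k\pm\dots+t^r$. Expanding~$|R_k|^2$ shows
that~$|e|^2\in\Lambda'$. As~$|e|^2$ has leading term~$\pm[r-k]$, we obtain~$[0],\dots,[r-4]\in\Lambda'$. All
coefficients used so far are independent of~$H$. For~$k\ge r-3$, we conclude with the
identity~$G_k=[k]+H[k-8]+t^{r-k}+t^{k-r}$.
\end{proof}

For the rest of the article, let~$b\ge2$ be an integer. A quantity is \emph{tame} if its modulus is at most~$b^\kappa$,
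where~$\kappa$ depends only on~$g$. A polynomial is tame if its coefficients are.

\begin{prop}
\label{cone}
Let~$q=\sum_{k=0}^r q_k[k]$ have real coefficients with~$q_r=1$ and~$|q_k|\le b-1$. Then there exist a tame~$H$ and a tame polynomial
\[N\in t^2+\mathrm{span}_\Z(1,t^5,t^6,\dots,t^r)\quad\text{with}\quad N_0\le-2,\quad N_r\ge1,\]
such that
\[q=\sum_{U\in\cF}w_U|U|^2-w_N|N|^2\]
for positive real numbers~$w_U$ and~$w_N$ whose inverses are tame.
\end{prop}

\begin{proof}
We first solve the problem with a real polynomial in place of~$N$.

\emph{Step 1.} Define~$x^*\in\R^{r+1}$ by~$q=4b([8]+[r-8])+\sum_k x^*_k[k]$, and let~$x$ range over the
cube~$\max_k|x_k-x_k^*|\le\frac12$. Since~$r-8\ge5$, we have~$|x_i|<b$ for~$i\le4$ and~$x_r\ge\frac12$. Put
\begin{align*}
Q_x&=\frac1{H^3}\sum_{U\in\cF}|U|^2+\frac1{2H}\sum_{i=1}^4\Big((b+x_i)|E_{8+i}|^2+(b-x_i)|E_{8-i}|^2\Big),\\
P_x&=-s+\frac1s\sum_{k=5}^rx_kt^k,\qquad\text{where } s=\sqrt{4bH-x_0}.
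\end{align*}
We have~$|E_{8\pm i}|^2=H^2+H[8]+H[r-8]\pm H[i]+O(1)$. Therefore
\begin{align*}
Q_x&=4bH+4b([8]+[r-8])+\sum_{i=1}^4x_i[i]+O(b/H),\\
|P_x|^2&=4bH-x_0-\sum_{k=5}^rx_k[k]+O(b/H).
\end{align*}
In coordinates, this reads~$Q_x-|P_x|^2-q=x-x^*+\eta(x)$, with~$\eta$ continuous and of size~$O(b/H)$.
Take~$H$ to be a large constant multiple of~$b$. Then~$x\mapsto x^*-\eta(x)$ maps the cube to itself, and
Brouwer's theorem provides an~$x$ with~$q=Q_x-|P_x|^2$. Every~$|U|^2$ with~$U\in\cF$ has weight at least~$H^{-3}$ in~$Q_x$.

\emph{Step 2.} Let~$\rho$ be a large constant multiple of~$H^5$. Round each coefficient of~$\rho P_x$ to a
nearest integer, add~$t^2$, and call the result~$N$. Since~$s$ and the coefficients of~$P_x$ are~$O(H)$, the
polynomial~$N$ has the required form, and~$\rho^{-2}|N|^2-|P_x|^2=O(H/\rho)$. By Lemma~\ref{lattice}, adding this
difference to~$Q_x$ amounts to changing the weights by~$O(H^2/\rho)$, which is less than~$\frac12H^{-3}$.
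This proves the statement with~$w_N=\rho^{-2}$.
\end{proof}

\section{Pants decompositions and multitwists}
\label{geometry}

\subsection{Coherent pairs}

We write~$i(\cdot,\cdot)$ for the geometric and~$\langle\cdot,\cdot\rangle$ for the algebraic intersection number,
both extended additively to multicurves. A positive crossing is one where the second curve passes from the right to the left of the first.
We often use the same symbol for an oriented curve and its homology class.

A pair~$(\cA,\cB)$ of oriented pants decompositions of~$\Sigma_g$ is \emph{coherent}
if~$i(A,B)=\langle A,B\rangle$ for all~$A\in\cA$ and~$B\in\cB$, and if every curve of either decomposition has
non-zero intersection number with the other decomposition. Its \emph{size} is~$n=i(\cA,\cB)$. The pair~$(\cB,-\cA)$
is then coherent as well, so what we say about~$\cA$ applies to~$\cB$.

A boundary curve of a subsurface is \emph{incoming} if the subsurface lies to its left, and \emph{outgoing}
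otherwise. In a pair of pants of~$\cA$, the arcs of~$\cB$ run from incoming to outgoing curves. So both kinds
of boundary occur, and the arcs cut the pair of pants into rectangles and one octagon. In particular,~$\cA\cup\cB$ fills.
Placing a unit square at each of the~$n$ intersection points yields a translation surface. The curves of~$\cA$ are the
cores of its horizontal cylinders and point east, those of~$\cB$ are the cores of its vertical cylinders and point
north, and each pair of pants contains one cone point, of angle~$4\pi$.

We describe chains of pairs of pants by words. Suppose we have reached a curve~$S$. The letter~$(+C)$ stands for
a pair of pants with incoming curves~$S$ and~$C$, and the chain continues from its outgoing curve, of class~$S+C$.
The letter~$(-C)$ stands for a pair of pants with incoming curve~$S$ and outgoing curves~$C$ and~$S-C$, and the chain continues from the latter.

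\begin{lem}
\label{merge}
Let~$(\cA,\cB)$ be coherent, and let~$P$ be a four-holed sphere formed by two pairs of pants adjacent along~$A\in\cA$.
Suppose that~$P$ has at least two incoming curves, and let~$C$ be one of them. Then~$A$ can be replaced by a curve that
cuts off a pair of pants containing~$C$ and another incoming curve of~$P$, so that the pair stays coherent. The size at most triples.
\end{lem}

\begin{proof}
A curve of~$\cB$ inside~$P$ would have algebraic, and hence geometric, intersection number zero with all of~$\cA$.
So~$\cB\cap P$ consists of arcs, and every curve of~$\cB$ meets~$\cA\setminus\{A\}$. We claim that some component
of~$P\setminus\cB$ touches both~$C$ and another incoming curve~$C'$. Otherwise, every arc adjacent to a component
touching~$C$ starts on~$C$, so the component on its other side touches~$C$ too. Then all components touch~$C$,
and none touches another incoming curve, which is absurd. The band sum of~$C$ and~$C'$ along an arc
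in~$P\setminus\cB$ is crossed positively by~$\cB$, exactly~$i(C,\cB)+i(C',\cB)$ times, and it is the curve we want.
\end{proof}

Now let~$F$ be a subsurface of genus one that is cut by homologically independent oriented curves, the \emph{meridians},
into a cycle of pairs of pants, each containing one boundary curve of~$F$. A \emph{longitude} is a simple closed
curve in~$F$ crossing every meridian once. We orient all longitudes in the same sense around the cycle, and we use two facts about them.
\begin{enumerate}
\item[(L1)] In a pair of pants, there is only one isotopy class of simple arcs between two given distinct boundary curves.
So all longitudes are images of one longitude~$X_0$ under twists along the meridians~$\gamma$, and there is exactly one
in each class~$X_0+\sum_\gamma m_\gamma\gamma$ with~$m_\gamma\in\Z$.
\item[(L2)] We can push parallel copies of a longitude to its left across the boundary curves of~$F$, one curve at a
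time and in any order. This gives a pants decomposition of~$F$ by longitudes. Passing an incoming curve adds its class.
\end{enumerate}

\begin{lem}
\label{spiral}
Let~$(\cA,\cB)$ be coherent of size~$n$. Suppose that~$\cA$ contains a chain
\[(-c)(+c)(+C_1)\cdots(+C_k)\]
starting at~$S_0$, with~$S_0,C_1,\dots,C_k$ homologically independent. Put~$S_j=S_0+C_1+\dots+C_j$, and let~$\ell$ be
a homology class supported in the first two pairs of pants with~$\langle c,\ell\rangle=\pm1$. Suppose that~$\cB$ contains
such a chain too, denoted with primes, and that~$\ell$ and~$\ell'$ are signed sums of at most~$K$ curves of~$\cA\cup\cB$, repetitions allowed.

Then there is a number~$\nu=O(Kn)$ with the following property. For all integers~$\nu_j,\nu_j'\ge\nu$, the chain in~$\cA$ can be replaced by
\[(+X)(+C_1)\cdots(+C_k)(-X),\qquad X=\ell+\sum_{j=0}^k\nu_jS_j,\]
and the chain in~$\cB$ by its analogue with primes, so that the new pair is coherent.
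\end{lem}

\begin{proof}
Let~$F$ be the subsurface formed by the chain in~$\cA$. We treat~$\cB$ in the same way, at the same time.

\emph{Step 1.} Let~$c_0=c$ and~$\bar c_0$ be the two curves between the first two pairs of pants. For~$j=1,\dots,k$,
apply Lemma~\ref{merge} to~$C_j$ in the four-holed sphere with incoming curves~$c_{j-1},\bar c_{j-1},C_j$ and outgoing
curve~$S_j$. This adds~$C_j$ to one of~$c_{j-1},\bar c_{j-1}$. We call the resulting two curves~$c_j,\bar c_j$,
so that~$c_j+\bar c_j=S_j$. Now the~$k+2$ distinct curves among the~$c_j$ and~$\bar c_j$ are meridians for~$F$.
Indeed, they have the same integer span as~$c,S_0,C_1,\dots,C_k$, and these classes are independent
because only~$c$ pairs non-trivially with~$\ell$. The pair is still coherent, of size~$O(n)$, and we work in its translation surface.

\emph{Step 2.} A longitude can be isotoped to pass through the cone point in each pair of pants of~$F$. So it is
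homotopic to a concatenation of saddle connections, one across the cylinder of each meridian~$\gamma$. Choose~$X_0$ so that
these have holonomy~$(x_\gamma,\pm1)$ with~$0\le x_\gamma<i(\gamma,\cB)$, and so
that~$\langle c,X_0\rangle=\langle c,\ell\rangle$. The meridians span the kernel of~$\langle c,\cdot\rangle$ on~$H_1(F;\Z)$, so
\[\ell=X_0+\sum_\gamma u_\gamma\gamma\quad\text{with } u_\gamma\in\Z.\]
The complement of the meridians in~$\Sigma_g$ is connected. For each~$\gamma$, the square tiling thus has a simple
cycle of edges that crosses~$\gamma$ once and no other meridian. Its algebraic intersection number with a curve
of the original or the modified pair is~$O(n)$, since the former are sums of boundedly many of the latter.
The same holds for~$X_0$, which is homotopic to an edge path of length~$O(n)$. Hence~$u_\gamma=O(Kn)$.

Take~$\nu=3+\max|u_\gamma|$. Since~$S_j=c_j+\bar c_j$, each of the classes~$X-S_0$,~$X$ and~$X+S_j$ has the
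form~$X_0+\sum m_\gamma\gamma$ with all~$m_\gamma\ge2$. By~(L1) and~(L2), the longitudes~$X,X+S_0,\dots,X+S_k$ decompose~$F$ into the desired chain.

\emph{Step 3.} Call a path eastward if it satisfies~$dx>|dy|$, and northward if it satisfies~$dy>|dx|$.
A longitude with all~$m_\gamma\ge2$ is homotopic to a concatenation of eastward saddle connections.
At a cone point of angle~$4\pi$, each of the two western separatrices makes an angle~$\pi$ with each of the two eastern ones, on one side.
So we can move each corner a little along a vertical separatrix, and obtain an eastward loop that avoids the cone points.
Thus all curves of the new~$\cA$ are homotopic to such eastward loops, and all curves of the new~$\cB$ to northward ones.
These cross only positively, so geometric and algebraic intersection numbers agree.

Finally,~$c_0+\bar c_0$ and all other interior curves of the original chain are sums of boundary curves of~$F$.
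So every original curve of~$\cB$ meets a curve of~$\cA$ that was not replaced. This applies to~$S'_0$. For a new
curve~$Z$ of~$\cB$, the class~$Z-S_0'$ is represented by a northward loop, so~$Z$ meets the same curve of~$\cA$ as~$S_0'$.
The same argument works with~$\cA$ and~$\cB$ exchanged.
\end{proof}

\subsection{A homeomorphism that multiplies by~$t$}

\begin{prop}
\label{construction}
Let~$H$ and~$N$ be as in Proposition~\ref{cone}. There exist a coherent pair~$\cA=\{A_e\}$,~$\cB=\{B_e\}$ of tame size
on~$\Sigma_g$, tame polynomials~$U_e$ that generate~$\cP$, signs~$\sigma_e$, an orientation-preserving homeomorphism~$h$,
and a homomorphism~$\iota\colon\cP+t\cP\to H_1(\Sigma_g;\Z)$ with the following properties.
\begin{enumerate}
\item We have~$\langle\iota(U),\iota(V)\rangle=U_0V_g-U_gV_0$ for all~$U,V\in\cP+t\cP$.
\item We have~$h(A_e)=\sigma_eB_e$ as oriented curves, and~$A_e=\sigma_e\iota(U_e)$ and~$B_e=\iota(tU_e)$ in homology.
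\item Every curve of~$\cA$ meets every curve of~$\cB$.
\item Each element of~$\cF$ occurs among the~$U_e$ with sign~$+1$, and~$N$ occurs with sign~$-1$.
\end{enumerate}
\end{prop}

\begin{proof}
We attach~$r$ handles to a torus, and use them differently for~$\cA$ and for~$\cB$.

\emph{Step 1.} In~$\R^2/\Z^2$, choose small squares~$D_1,\dots,D_r$ with sides of slope~$\pm1$. We place them in disjoint
horizontal strips and in disjoint vertical strips, in the following orders:
\[
\begin{array}{ll}
\text{from bottom to top:}& D_3,\ D_1,\ D_4,\ \dots,\ D_{r-1},\ D_r,\ D_2,\\[2pt]
\text{from right to left:}& D_4,\ D_2,\ D_5,\ \dots,\ D_r,\ D_1,\ D_3.
\end{array}
\]
For each square, cut along two opposite sides. Then glue the two inner edges to each other, and the two outer edges
to each other, by translation. Each square contributes a handle, so we obtain~$\Sigma_g$. Let~$\xi$ and~$\zeta$ be the
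classes of the horizontal and vertical circles between the strips, oriented east and north.

In the horizontal strip of a square~$D$, draw two piecewise linear closed curves of the torus, homotopic to the horizontal circle and
satisfying~$dx\ge|dy|$. We let them traverse~$D$ along its two midlines and meet once more outside~$D$. The curve~$\alpha_1$
that runs parallel to the cuts survives the regluing. The other curve splits into a curve~$c\subset D$ and a
curve~$\bar c$. These two decompose the strip as~$(-c)(+c)$, and~$\alpha_1$ is a longitude for them. Resolving the
crossings of~$\alpha_1$ with~$m-1$ parallel copies of~$c$ and of~$\bar c$ gives the longitude~$\alpha_m=\alpha_1+(m-1)\xi$.
It still satisfies~$dx\ge|dy|$. By~(L2), the curves~$\alpha_m$ and~$\alpha_{m+1}$ decompose the strip
as~$(+\alpha_m)(-\alpha_m)$, up to isotopy. In the vertical strip of~$D$, we likewise obtain a decomposition~$(-c)(+c)$
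and curves~$\beta_m$, all satisfying~$dy\ge|dx|$.

The class~$\xi-\alpha_1$ is that of an anticlockwise loop around the cut to the right of~$\alpha_1$, and similarly
for~$\zeta-\beta_1$. The loops around the two cuts have opposite classes. If the cuts have slope~$1$, then~$\alpha_1$
and~$\beta_1$ traverse~$D$ in the same direction. If they have slope~$-1$, the directions are opposite.
So by choosing the cuts, and the orientation of a loop~$\delta$ around one of them, we can achieve
\[\alpha_m=m\xi\pm\delta,\qquad\beta_m=m\zeta\pm\delta\]
with any two prescribed signs. We write~$\delta_k$ for the loop belonging to~$D_k$.

\emph{Step 2.} Consider the polynomials
\[\ell_1=t(W-t^r),\quad \ell_2=N-N_0W,\quad \ell_3=t(N-N_rW),\quad \ell_k=t^k\ \ (4\le k\le r).\]
They lie in the span of~$t,\dots,t^r$. Modulo~$t^5,\dots,t^r$, the first three
equal~$t$,~$t^2$ and~$t^3+(N_0-N_r)t$. So~$W,tW,\ell_1,\dots,\ell_r$ is a basis of~$\cP+t\cP$.
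Let~$\iota$ send it to~$\xi,\zeta,\delta_1,\dots,\delta_r$. This map is injective and satisfies~(1). From now on we omit it from the notation.

In the first two horizontal strips and in the first two vertical strips, we take the decomposition~$(-c)(+c)$.
In the others, we take the decompositions given by the following curves, choosing the signs in Step~1 accordingly.
\[
\begin{array}{lll}
\text{horizontal:}& D_k\ \ (4\le k\le r)& \alpha_1=W\pm\ell_k=E_k,\\[2pt]
& D_2& \alpha_{-N_0-1}=(-N_0-1)W-\ell_2=-W-N,\\[5pt]
\text{vertical:}& D_{k+1}\ \ (4\le k<r)& \beta_1=tW\pm\ell_{k+1}=tE_k,\\[2pt]
& D_1& \beta_2=2tW-\ell_1=tE_r,\\[2pt]
& D_3& \beta_{N_r}=N_rtW+\ell_3=tN.
\end{array}
\]
Together with the circles between the strips, this defines a horizontal decomposition~$\cA$ and a vertical
decomposition~$\cB$. After small parallel displacements, their curves are transverse. By the inequalities on~$dx$ and~$dy$, all crossings
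are positive. Each of the four curves~$c$ that we use meets the curve listed above for its square,
since~$\langle c,\delta\rangle=\pm1$. Every other curve meets the circles of the other decomposition. So the pair is coherent, and its size is tame.

\emph{Step 3.} Start at the circle~$W$ below the first strip, and leave out the last strip. Then~$\cA$ reads
\[(-c)(+c)\,(-\tilde c)(+\tilde c)\,(+E_4)(-E_4)\cdots(+E_r)(-E_r),\]
and~$\cB$ has the same form, with~$tW$ and~$tE_k$ in place of~$W$ and~$E_k$. For~$i<j$, Lemma~\ref{merge}
turns~$(-E_i)(+E_j)$ into~$(+E_j)(-E_i)$. After a bounded number of such moves on both sides, the word is
\[(-c)(+c)\,(-\tilde c)(+\tilde c)\,(+E_4)\cdots(+E_r)\,(-E_4)\cdots(-E_r).\]

\emph{Step 4.} Apply Lemma~\ref{spiral} to the chain~$(-\tilde c)(+\tilde c)(+E_4)\cdots(+E_r)$ and its counterpart in~$\cB$,
with~$\ell=\ell_1$ and~$\ell'=\ell_2$. The partial sums~$S_j$ form a basis of
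\[\mathcal V=\mathrm{span}_\Z(1,t^4,t^5,\dots,t^r),\]
we have~$S_j'=tS_j$, and~$\ell_1-\ell_2/t\in\mathcal V$. So we can choose tame integers~$\nu_j,\nu'_j\ge\nu$
with~$\ell_1+\sum\nu_jS_j=\ell_2/t+\sum\nu_j'S_j$. The new curves then have classes~$X$ and~$tX$, for a
polynomial~$X\in t+\mathcal V$.

Apply Lemma~\ref{spiral} once more, to the chain~$(-c)(+c)(+X)(+E_4)\cdots(+E_r)$ and its counterpart,
with~$\ell=\ell_3$ and~$\ell'=\ell_4$. Now the partial sums form a basis of~$\mathcal V+\Z t$, which contains~$\ell_3-\ell_4/t$.
So we can arrange that the new curves have classes~$Y$ and~$tY$, with~$Y\in t^3+\mathcal V+\Z t$.

In both applications~$K$ is tame. Indeed, the table expresses~$\ell_1,\dots,\ell_4$ by curves that are never replaced.
Hence~$X$,~$Y$ and the size of the final pair are tame. The coefficients of~$1$ and~$t^r$ in~$X$ and in~$Y$ are positive,
because this holds for the~$S_j$, while the~$\ell_k$ involve neither~$1$ nor~$t^g$.

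\emph{Step 5.} Apart from the last strip,~$\cA$ is now given by the word
\[(+Y)(+X)(+E_4)\cdots(+E_r)\,(-Y)(-X)(-E_4)\cdots(-E_r),\]
and~$\cB$ by the same word multiplied by~$t$. For each curve of this part of~$\cA$, let~$U_e$ be its class and
let~$\sigma_e=1$. These polynomials include all of~$\cF$, and their coefficients of~$1$ and~$t^r$ are positive.
The two remaining curves of~$\cA$ are~$-N$ and~$-W-N$, and those of~$\cB$ are~$tN$ and~$t(W+N)$. For them, we
take~$U_e=N$ and~$U_e=W+N$, with~$\sigma_e=-1$. This gives~(4). Property~(3) follows from~(1), since~$N_0\le-2$ and~$N_r\ge1$.
The polynomials~$W,E_4,\dots,E_r,X,N,Y$ generate~$\cP$.

The first pair of pants in the last horizontal strip has oriented boundary~$W$,~$N$,~$-W-N$, and the second one has the opposite boundary.
The same holds in the last vertical strip, up to the factor~$t$. So matching~$\sigma_eA_e$ with the curve~$B_e$ of
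class~$tU_e$ in the corresponding position matches all pairs of pants together with their boundary orientations.
Gluing orientation-preserving homeomorphisms between corresponding pairs of pants yields~$h$.
\end{proof}

\subsection{Products with multitwists}

Let~$T_e$ be the Dehn twist along~$A_e$ that acts on homology by~$x\mapsto x+\langle A_e,x\rangle A_e$. For an
integer vector~$a=(a_e)$, we write~$T^a=\prod_e T_e^{a_e}$.

\begin{lem}
\label{linear}
In the situation of Proposition~\ref{construction}, the characteristic polynomial~$p_a$ of~$hT^a$ on~$H_1(\Sigma_g;\Z)$ is
\[p_a(t)=p_0(t)-t^g\sum_ea_e|U_e|^2.\]
\end{lem}

\begin{proof}
Let~$\Phi$ be any symplectic automorphism with~$\Phi\iota(U)=\iota(tU)$ for all~$U\in\cP$. The action of each~$hT^a$
is of this kind, since the twists fix~$\iota(\cP)$. Let~$p$ be the characteristic polynomial of~$\Phi$, and
put~$v=\iota(1)$ and~$c_m=\langle v,\Phi^mv\rangle$. Then~$c_m=0$ for~$|m|<g$, and~$c_g=1$.

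Consider the series~$G=\sum_{m\ge g}c_mt^{-m}$. For~$k<g$, the coefficient of~$t^k$ in~$pG$
equals~$\langle v,\Phi^{-k}p(\Phi)v\rangle=0$. Thus~$pG=t^g$. Now let~$U\in\cP$ and~$u=\iota(U)=U(\Phi)v$. Then
\[\langle u,(t-\Phi)^{-1}\Phi u\rangle=\sum_{i,j=0}^rU_iU_j\sum_{m\ge1}c_{m+j-i}\,t^{-m}=|U|^2G.\]
By the determinant formula for a perturbation of rank one, the map~$x\mapsto\Phi(x+a\langle u,x\rangle u)$, for~$a\in\Z$, has
characteristic polynomial~$p\cdot(1-a|U|^2G)=p-at^g|U|^2$. We apply this to one curve after the other.
\end{proof}

We need two known results. The first is Ivanov's inequality~\cite[Lemma~4.2]{Ivanov}: for curves~$\gamma$ and~$\gamma'$,
\begin{equation}
\label{ivanov}
i(T^a\gamma,\gamma')\ge\sum_e(|a_e|-2)\,i(\gamma,A_e)\,i(A_e,\gamma')-i(\gamma,\gamma').
\end{equation}
The second is that the spectral radius on homology of a pseudo-Anosov homeomorphism is at most its stretch factor,
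with equality exactly if the invariant foliations are orientable; see Band and Boyland~\cite[Lemma~4.3]{BB}.

\begin{lem}
\label{twist}
Let~$(\cA,\cB)$ be a coherent pair of size~$n$ in which every curve of~$\cA$ meets every curve of~$\cB$. Let~$h$ be an
orientation-preserving homeomorphism with~$h(A_e)=\sigma_eB_e$. After replacing~$h$ by a suitable~$hT^\mu$, the following hold.
\begin{enumerate}
\item The spectral radius of~$h$ on homology is at most~$3n^2$.
\item If~$\sigma_ea_e\ge21n^3$ for all~$e$, then~$f=hT^a$ is isotopic to a pseudo-Anosov homeomorphism with orientable invariant foliations.
\end{enumerate}
\end{lem}

\begin{proof}
Put~$\|\gamma\|=i(\gamma,\cA)+i(\gamma,\cB)$. For a hyperbolic metric, the geodesics of~$\cA\cup\cB$ cut the surface into convex
polygons, in which two segments meet at most once. Hence~$i(\gamma,\gamma')\le\|\gamma\|\|\gamma'\|$.
Let~$\cC=h^{-1}(\cA)$ and~$k_e=i(\cC,A_e)$. Then~$k_e\ge1$,~$\sum k_e=n$ and~$\langle\cC,A_e\rangle=\sigma_ek_e$.

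\emph{Step 1.} Let~$\gamma$ be an oriented multicurve with~$m_e:=i(A_e,\gamma)=\langle A_e,\gamma\rangle$ for all~$e$.
We claim that~$\gamma=T^\mu\gamma_0$ for some~$\mu$, where~$i(\gamma_0,\cC)\le\sum m_ek_e$, and where~$T^{\mu'}\gamma_0$ can be
isotoped to cross~$\cC$ only positively whenever~$\sigma_e\mu'_e\ge1$ for all~$e$.

Thicken the curves~$A_e$ to annuli. In the remaining pairs of pants, all arcs of~$\gamma$ and of~$\cC$ join distinct boundary curves.
So we can isotope~$\gamma$ to be disjoint from~$\cC$ there. Identify each annulus with~$\R/\Z\times[0,1]$ so that the arcs
of~$\cC$ are vertical, and straighten the arcs of~$\gamma$. As the latter are disjoint, their horizontal displacements differ by
less than one. After twisting, all displacements lie in~$(-1,1)$. This defines~$\gamma_0$, and each of its arcs meets each arc of~$\cC$ at most once.
After one or more further twists of sign~$\sigma_e$, all displacements have the same sign, and the arcs cross~$\cC$ like~$\sigma_eA_e$. This proves the claim.

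Applying the claim to~$\cB$, we can replace~$h$ so that~$i(\cB,\cC)\le n^2$. Then~$\|\cC\|\le2n^2$, and every curve~$\gamma$ satisfies
\begin{equation}
\label{Cbound}
i(\gamma,\cC)\le2n^2\|\gamma\|.
\end{equation}
It follows that~$\|h\gamma\|=i(\gamma,\cC)+i(\gamma,\cA)\le3n^2\|\gamma\|$, which gives the first assertion.

\emph{Step 2.} Let~$\gamma$ be an essential curve, and put~$x_j=i(f^j\gamma,\cA)$. Then~$\|f^j\gamma\|=x_j+x_{j-1}$ is positive,
and~$x_{j+1}=i(T^af^j\gamma,\cC)$. By~\eqref{ivanov} and~\eqref{Cbound},
\[x_{j+1}\ge(21n^3-2)x_j-2n^2(x_j+x_{j-1}).\]
If the sequence~$(x_j)$ were periodic, this would fail at its maximum. So~$f$ has no periodic curve, and it is pseudo-Anosov
by the Nielsen--Thurston classification~\cite{Thurston}.

\emph{Step 3.} Call an oriented curve~$\gamma$ \emph{good} if~$m_e=i(A_e,\gamma)=\langle A_e,\gamma\rangle$ and~$\|\gamma\|\le4nm_e$
for all~$e$. The curves of~$\cB$ are good. We show that if~$\gamma$ is good, then so is~$f\gamma$.

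Write~$\gamma=T^\mu\gamma_0$ as in Step~1. By~\eqref{ivanov} and~\eqref{Cbound},
\[\sum_e|\mu_e|m_ek_e\le i(\gamma,\cC)+3\sum_em_ek_e\le5n^2\|\gamma\|,\]
so~$|\mu_e|\le20n^3$. Hence~$T^a\gamma=T^{a+\mu}\gamma_0$ crosses~$\cC$ only positively. Applying~$h$, we get
\[i(A,f\gamma)=\langle A,f\gamma\rangle=\langle A,h\gamma\rangle+\sum_e|a_e|\,m_e\,i(A,B_e)\qquad\text{for all }A\in\cA.\]
Put~$m=\sum m_e$ and~$z=\sum|a_e|m_e\ge21n^3m$. We have
\[\sum_{A\in\cA}|\langle A,h\gamma\rangle|\le i(\gamma,\cC)\le8n^3m\le z/2.\]
So~$i(A,f\gamma)\ge z/2$ for all~$A$, while~$\|f\gamma\|\le nz+z/2+m\le2nz$. Thus~$f\gamma$ is good.

For~$B\in\cB$ and all~$j\ge0$, we conclude that~$i(\cA,f^jB)=\langle\cA,f^jB\rangle$. The exponential growth rate of the left-hand side
is the stretch factor of~$f$, see~\cite[Expos\'e~12]{FLP}. That of the right-hand side is at most the spectral radius of~$f$ on homology.
So the two numbers agree, and the foliations are orientable.
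\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Let~$p$ be as in~(1), and write~$t^{-g}p=[g]-\tau q$. Then~$q$ satisfies the assumptions of Proposition~\ref{cone}
with~$b=\lceil\tau^{2\varepsilon}\rceil+1$. Take~$H$,~$N$ and the weights from that proposition, and take the data of
Proposition~\ref{construction}, with~$h$ normalised as in Lemma~\ref{twist}. The normalisation does not affect the properties in Proposition~\ref{construction}.
The characteristic polynomial of~$h$ is reciprocal, and it is tame by Lemma~\ref{twist}. So we can write it
as~$t^g([g]-q')$ with a tame~$q'\in\Lambda$. By Lemmas~\ref{linear} and~\ref{twist}, it suffices to find integers~$a_e$ with
\[\sum_ea_e|U_e|^2=\tau q-q'\qquad\text{and}\qquad\sigma_ea_e\ge21n^3.\]
For each~$U\in\cF$, pick one index~$e$ with~$U_e=U$ and set~$a_e=\lfloor\tau w_U\rfloor$. For the index with~$U_e=N$,
set~$a_e=-\lfloor\tau w_N\rfloor$. For all other indices, set~$a_e=21n^3\sigma_e$. The equation then holds up to a tame element
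of~$\Lambda$. By Lemma~\ref{lattice}, we can remove this error by tame changes of the exponents belonging to~$\cF$.

The exponents belonging to~$\cF$ and to~$N$ now satisfy~$\sigma_ea_e\ge\tau b^{-\kappa}-b^\kappa$, and we
have~$21n^3\le b^\kappa$, for some~$\kappa$ that depends only on~$g$. So we are done if~$\tau\ge2b^{2\kappa}$.
Since~$b\le3\tau^{2\varepsilon}$ and~$\tau\ge1/\varepsilon$, this holds once~$\varepsilon<1$ is small enough in terms of~$g$. This proves~(1).

Now let~$\lambda$ be as in~(2), of degree~$2d$. Let~$p$ be its minimal polynomial multiplied by~$(t-1)^{2g-2d}$. This polynomial is reciprocal.
Its roots other than~$\lambda$ have modulus at most~$\lambda^\varepsilon$, so~$\tau\ge\lambda-2g\lambda^\varepsilon$.
Its coefficients have modulus at most~$4^g\,\mathrm{M}(\lambda)\le4^g\lambda^{1+\varepsilon}$. Hence~(1) applies as soon as~$\lambda$
exceeds a constant that depends only on~$g$, and the stretch factor we obtain is~$\lambda$. Below this constant, the coefficients of~$p$ are bounded,
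so only finitely many numbers remain. \qed

\subsection{Proof of Theorem~\ref{salem}}

\emph{(a) implies (b)}: A Salem number satisfies~$\mathrm{M}(\lambda)=\lambda$, so Theorem~\ref{main} applies.

\emph{(b) implies (c)}: This is immediate.

\emph{(c) implies (a)}: This is Proposition~\ref{obstruction}. \qed

\subsection{Proof of Corollary~\ref{fields}}

A reciprocal stretch factor~$\lambda$ with orientable foliations on~$\Sigma_g$ has degree at most~$2g$,
and~$\Q(\lambda+\lambda^{-1})$ has index two in~$\Q(\lambda)$.

Conversely, let~$\theta$ be the involution of~$L$ that fixes a subfield of index two. By Dirichlet's unit theorem, the logarithmic
embedding maps the positive units~$(u/\theta(u))^2$, for~$u$ a unit of~$L$, onto a lattice in the~$(-1)$-eigenspace of~$\theta$. This eigenspace contains the vector with
entry~$1$ at the inclusion~$L\subset\R$, entry~$-1$ at its composition with~$\theta$, and entry~$0$ at all other places.
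Approximating large multiples of this vector by lattice points, we find arbitrarily large units~$\lambda$
with~$\theta(\lambda)=\lambda^{-1}$ whose images under all other embeddings of~$L$ stay bounded. Once~$\lambda$ is large, only the inclusion
sends~$\lambda$ to itself, so~$\Q(\lambda)=L$. Moreover,~$\mathrm{M}(\lambda)/\lambda$ is bounded, and Theorem~\ref{main} applies. \qed

\begin{thebibliography}{99}
\bibitem{BRW} H.\ Baik, A.\ Rafiqi, C.\ Wu: \emph{Is a typical bi-Perron algebraic unit a pseudo-Anosov dilatation?}, Ergodic Theory Dynam.\ Systems~\textbf{39} (2019), 1745--1750.
\bibitem{BB} G.\ Band, P.\ Boyland: \emph{The Burau estimate for the entropy of a braid}, Algebr.\ Geom.\ Topol.~\textbf{7} (2007), 1345--1378.
\bibitem{Fathi} A.\ Fathi: \emph{Dehn twists and pseudo-Anosov diffeomorphisms}, Invent.\ Math.~\textbf{87} (1987), 129--151.
\bibitem{FLP} A.\ Fathi, F.\ Laudenbach, V.\ Po\'enaru: \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque~\textbf{66--67}, 1979.
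\bibitem{Fried} D.\ Fried: \emph{Growth rate of surface homeomorphisms and flow equivalence}, Ergodic Theory Dynam.\ Systems~\textbf{5} (1985), 539--563.
\bibitem{Ivanov} N.\ V.\ Ivanov: \emph{Subgroups of Teichm\"uller modular groups}, Transl.\ Math.\ Monogr.~\textbf{115}, Amer.\ Math.\ Soc., 1992.
\bibitem{Kenyon} R.\ Kenyon: \emph{Pseudo-Anosov mappings and toral automorphisms}, arXiv:1912.09385.
\bibitem{LL} E.\ Lanneau, L.\ Liechti: \emph{Trace field degrees of Abelian differentials}, arXiv:2202.05547.
\bibitem{LP} L.\ Liechti, J.\ Pankau: \emph{The geometry of bi-Perron numbers with real or unimodular Galois conjugates}, arXiv:2009.03647.
\bibitem{LM} D.\ D.\ Long, H.\ R.\ Morton: \emph{Hyperbolic 3-manifolds and surface automorphisms}, Topology~\textbf{25} (1986), 575--583.
\bibitem{Pankau} J.\ Pankau: \emph{Salem number stretch factors and totally real fields arising from Thurston's construction}, Geom.\ Topol.~\textbf{24} (2020), 1695--1716.
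\bibitem{Papadopoulos} A.\ Papadopoulos: \emph{Diff\'eomorphismes pseudo-Anosov et automorphismes symplectiques de l'homologie}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.~\textbf{15} (1982), 543--546.
\bibitem{Shin} H.\ Shin: \emph{Algebraic degrees of stretch factors in mapping class groups}, Algebr.\ Geom.\ Topol.~\textbf{16} (2016), 1567--1584.
\bibitem{Strenner} B.\ Strenner: \emph{Algebraic degrees of pseudo-Anosov stretch factors}, Geom.\ Funct.\ Anal.~\textbf{27} (2017), 1497--1539.
\bibitem{Thurston} W.\ Thurston: \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull.\ Amer.\ Math.\ Soc.~\textbf{19} (1988), 417--431.
\end{thebibliography}

\end{document}
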